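\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem,booktabs,array}

\newtheorem*{restatedinner}{\restatedname}
\newenvironment{restated}[2]{\def\restatedname{#1~\ref{#2}}\begin{restatedinner}}{\end{restatedinner}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
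\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\bd}{\operatorname{bd}}

\title{\bfseries A $G$-Invariant Existence Theorem for Designs\\ with Applications to Optical Orthogonal Codes\\ and Cyclic Steiner Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix integers $k>t\ge2$, and let $G$ be a semiregular permutation group of
large degree $v$. Chee recently determined when a free $G$-invariant
$t$-$(v,k,1)$ packing can cover almost all $t$-subsets. We prove an exact
theorem: a nearly complete $G$-invariant $t$-graph with free edges has a free
$G$-invariant decomposition into $k$-cliques if and only if the corresponding
linear system is solvable in integers. For Steiner systems with $t\le4$, this
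criterion reduces to the natural counting conditions, and for $t=5$ it does
not. For every fixed block size and all large $v$, we deduce the exact maximum
size of an optical orthogonal code with correlation one, the existence of
difference families in all groups of admissible order, and the existence of
cyclic Steiner $2$-designs and cyclic Steiner quadruple systems of all
admissible orders. We also reduce the error term in Chee's theorem to the
optimal $O(v^{t-1})$ for groups with boundedly many generators, and we remove
the codegree hypothesis from his theorem for arbitrary permutation groups.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $v>w>\lambda\ge1$. A \emph{$(v,w,\lambda)$ optical orthogonal code} (OOC)
is a family $\cC$ of $w$-subsets of $\ZZ_v$ such that
$|C\cap(C'+a)|\le\lambda$ for all $C,C'\in\cC$ and $a\in\ZZ_v$, unless $C=C'$
and $a=0$. These codes go back to Chung, Salehi and Wei \cite{CSW}. Their
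maximum size $\Phi(v,w,\lambda)$ obeys the \emph{Johnson bound}, which without
its integer parts reads
\begin{equation}\label{eq:johnson}
 \Phi(v,w,\lambda)\le\frac{(v-1)(v-2)\cdots(v-\lambda)}{w(w-1)\cdots(w-\lambda)}.
\end{equation}

A \emph{$t$-$(v,k,1)$ packing} is a family of $k$-subsets (\emph{blocks}) of a
$v$-set that covers each $t$-subset at most once. It is a \emph{Steiner system}
$S(t,k,v)$ if it covers them all. A packing invariant under a permutation group
$G$ is \emph{free} if each block has $|G|$ images, and it is \emph{cyclic} if
$G$ is $\ZZ_v$ acting by translation. A $(v,w,\lambda)$ OOC is a set of orbit
representatives of a free cyclic $(\lambda+1)$-$(v,w,1)$ packing. Thus equality
in \eqref{eq:johnson} asks for a free cyclic Steiner system.

Exact results are known for small blocks or special orders. The value of
$\Phi(v,w,1)$ is known for $w=3$ \cite{BW,CSW} and $w=4$ \cite{ZCF}. The orders
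of cyclic $S(2,k,v)$ were determined by Peltesohn \cite{Peltesohn} for $k=3$
and by Zhang, Feng and Wang \cite{ZFW} for $k=4$. For every $k$, Wilson
\cite{Wilson72} treated large prime orders by cyclotomy. To our knowledge,
there is no $k\ge5$ for which all large orders have been settled. Liu and Feng
\cite{LiuFeng} recently determined the orders of the cyclic $S(3,4,v)$ whose
block orbits are invariant under negation. All odd prime factors of these
orders are congruent to $1$ or $5$ modulo $12$, and they record that the
general cyclic problem is open.

When no group is prescribed, Keevash \cite{Keevash14} proved that Steiner
systems exist for all large $v$ that satisfy the divisibility conditions. Other
proofs appear in \cite{DP24,GKLO,Keevash24}. For a prescribed group, the closest
result is the $G$-invariant Erd\H{o}s--Hanani theorem of Chee \cite{Chee}.
Suppose that $G$ is \emph{semiregular}, meaning that only the identity has a
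fixed point. Chee showed that free $G$-invariant packings can cover all but
$o(v^t)$ of the $t$-subsets precisely when all but $o(v^t)$ of them have trivial
stabiliser. In particular, \eqref{eq:johnson} is asymptotically tight. He
derived this from a theorem on arbitrary permutation groups with a codegree
hypothesis. He left open whether that hypothesis is needed, and he noted that
the existence of Steiner systems with a prescribed semiregular group is open.

We prove the exact form of Chee's theorem for free packings. For every
semiregular group of large degree, the only obstruction to a free invariant
decomposition of a nearly complete hypergraph is a system of linear equations
over the integers (Theorem~\ref{thm:main}). We solve this system for Steiner
systems with $t\le4$, and for larger $t$ under a coprimality condition
(Theorem~\ref{thm:steiner}). We also sharpen Chee's error term
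(Theorem~\ref{thm:packing}) and remove his codegree hypothesis
(Theorem~\ref{thm:general}).

The proof of Theorem~\ref{thm:main} follows the plan of Delcourt and Postle
\cite{DP24} and of Keevash \cite{Keevash24}. We set aside a sparse random
reserve, build an absorber for all its divisible subgraphs, and cover the
remaining edges by a hypergraph matching. As in \cite{Chee}, the matching is a
matching of orbits. From \cite{Keevash24} we take the idea of generating a
lattice modulo a constant by few cliques, whose number is bounded by the length
of a chain of subgroups. From \cite{DP24} we take the use of gadgets in place
of repeated edges, the grouping of consecutive copies, and private absorbers.
The regularisation step is that of Glock, K\"uhn, Lo and Osthus \cite{GKLO}.

The main difficulty is to spread the generating cliques evenly. Keevash uses
random permutations of the points for this, and these do not commute with $G$.
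Our new ingredient, Lemma~\ref{lem:generate}, passes to ordered cliques, where
a transitive group of symmetries does commute with $G$. A monotone coupling
then shows that each given clique is generated with probability at least one
half.

\section{Group Actions and Main Results}\label{sec:main}

We fix $k>t\ge2$ and write
\[
 r=\binom kt,\qquad n_j=\binom{k-j}{t-j},\qquad N=n_0n_1\cdots n_{t-1}.
\]
The group $G$ has order $m$ and acts on a set $V$ of $v$ points. Except in
Theorem~\ref{thm:general}, it is semiregular. A set is \emph{free} if its
stabiliser is trivial. It is \emph{separated} if its $t$-subsets are free and
lie in distinct orbits. As in \cite{Chee}, $\nu_t(G)$ counts the $t$-subsets
that are not free, $\iota(G)$ counts the involutions of $G$, and $P_G(v,k,t)$
is the largest size of a free $G$-invariant $t$-$(v,k,1)$ packing. The least
number of generators of $G$ is $d(G)$. We abbreviate $f\cup\{z\}$ to $f\cup z$.

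A \emph{$t$-graph} $F$ is a set of $t$-sets, called \emph{edges}, and $V(F)$ is
their union. A \emph{clique} is a set all of whose $t$-subsets are edges. A
\emph{decomposition} is a family of $k$-cliques that covers each edge exactly
once. We regard $t$-graphs as integer vectors indexed by $t$-sets. For a
$k$-set $B$, let $\partial B$ be the sum of its $t$-subsets. For a vector
$\bx$, let $\deg_\bx(f)$ be the sum of its entries at the supersets of $f$. We
call $\bx$ \emph{divisible} if $n_{|f|}$ divides $\deg_\bx(f)$ whenever
$|f|\le t$. Each $\partial B$ is divisible, and so is $N\bx$ for every $\bx$.
The following result holds for all $k>t\ge0$.

\begin{theorem}[Graver and Jurkat \cite{GJ}; Wilson \cite{Wilson73}]\label{thm:wilson}
On a set of at least $k+t$ points, every divisible vector is an integer
combination of the vectors $\partial B$.
\end{theorem}

Let $X$ be the set of all orbits of $t$-subsets of $V$, free or not. Write
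$[T]$ for the orbit of $T$, and extend this linearly to a map $\bx\mapsto[\bx]$
into $\ZZ^X$. Let $\Lambda\le\ZZ^X$ be generated by the vectors $[\partial B]$,
over all $k$-subsets $B$ of $V$. Theorem~\ref{thm:wilson} gives
$N\ZZ^X\subseteq\Lambda$.

\begin{definition}
Let $H$ be a $G$-invariant $t$-graph on $V$ with free edges, and let
$\overline H\in\ZZ^X$ be the sum of the orbits in $H$. We call $H$
\emph{$G$-divisible} if $\overline H\in\Lambda$. We call $H$
\emph{$\eta$-dense} if every $(t-1)$-subset of $V$ lies in at least $(1-\eta)v$
edges.
\end{definition}

If $\overline H=\sum_i[\partial B_i]$, then each edge of $H$ lies in $gB_i$ for
exactly one pair $(g,i)$. The sets $gB_i$ therefore form a free $G$-invariant
decomposition of $H$, and every such decomposition arises in this way. So
$G$-divisibility is the relaxation in which blocks may be taken with negative
coefficients. Our main result is that nothing is lost in this relaxation.

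\begin{theorem}[$G$-invariant existence theorem]\label{thm:main}
There are $\varepsilon>0$ and $v_0$, depending only on $k$ and $t$, such that
the following holds for every semiregular group $G$ of degree $v\ge v_0$. An
$\varepsilon$-dense $t$-graph has a free $G$-invariant decomposition if and
only if it is $G$-divisible.
\end{theorem}

In an $S(t,k,v)$, each $j$-subset lies in $\lambda_j=\binom{v-j}{t-j}/n_j$
blocks. We use the convention $\gcd(m,0)=m$.

\begin{theorem}[Steiner systems]\label{thm:steiner}
Let $G$ be semiregular of order $m$ and degree $v\ge v_0(k,t)$. A free
$G$-invariant $S(t,k,v)$ exists if and only if the complete $t$-graph has free
edges and is $G$-divisible. A necessary condition is that
\begin{equation}\label{eq:count}
 \lambda_j\text{ is an integer multiple of }\gcd(m,j),\qquad 0\le j\le t.
\end{equation}
This condition is sufficient if no prime $p\le t-2$ divides both $k$ and $m$.
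In particular, it is sufficient whenever $t\le4$.
\end{theorem}

Example~\ref{ex:five} below shows that the last assertion fails for $t=5$.

\begin{theorem}[Packings]\label{thm:packing}
There are $\varepsilon_0,c>0$ and $v_0$, depending only on $k$ and $t$, with the
following property. Let $G$ be semiregular of order $m$ and degree $v\ge v_0$,
with $\iota(G)\le\varepsilon_0v$ if $t=2$. Then
\[
 0\le\binom vt-\nu_t(G)-\binom ktP_G(v,k,t)\le c\,\bigl(v+m\,d(G)\bigr)v^{t-2}.
\]
\end{theorem}

The first inequality is \cite[Proposition~2]{Chee}. In place of the last
expression, \cite[Theorem~4]{Chee} gives $o(v^t)+O(\nu_t(G))$. Our bound is
$O(v^{t-1}\log v)$ for all groups, and $O(v^{t-1})$ if $d(G)$ is bounded. The
latter order cannot be lowered: if $k-t+1$ does not divide $v-t+1$, then every
$(t-1)$-set lies in an uncovered $t$-set.

For an arbitrary permutation group $G$, let $\alpha_{k,t}(G)$ be the mean of
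$\sum_{g\ne1}\binom{|B\cap gB|}{t}$ over all $k$-subsets $B$. It is an upper
bound for the proportion of $k$-subsets that are not separated.

\begin{theorem}[Arbitrary groups]\label{thm:general}
For every $\zeta>0$ there are $c$ and $v_0$, depending only on $k,t,\zeta$,
such that every permutation group $G$ of degree $v\ge v_0$ satisfies
\[
 P_G(v,k,t)\ge\bigl(1-\zeta-c\,\alpha_{k,t}(G)\bigr)\binom vt\Big/\binom kt .
\]
\end{theorem}

Hence $\alpha_{k,t}(G)\to0$ by itself gives asymptotically optimal packings,
which answers the last question in \cite{Chee}.

\begin{example}\label{ex:five}
Let $(t,k)=(5,6)$, $v\equiv28\pmod{240}$ and $G=\ZZ_v$. The recursion
$\lambda_j=\lambda_{j+1}(v-j)/(6-j)$ shows that \eqref{eq:count} holds. We show
that there is nevertheless no free cyclic $S(5,6,v)$.

Let $g\in G$ have order four, and partition $V$ into $V_0,\dots,V_3$ with
$gV_i=V_{i+1}$, indices modulo four. For a $6$-set $B$, put $a_i=|B\cap V_i|$,
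$a=a_0+a_2$ and
\[
 \phi(B)=\frac12\binom a5+\frac12\binom{6-a}5+\frac14(a-3)(a_0-a_2)(a_1-a_3).
\]
Then $\phi(gB)=\phi(B)$. The cases $a$ even, $a=3$ and $a\in\{1,5\}$ show that
$\phi(B)$ is an integer. Thus the sum of $\phi$ over a free system is divisible
by four. The first two terms contribute $\binom{v/2}5$ to this sum. The third
term is cubic in the characteristic vector of $B$, so its sum over the blocks
is proportional to its sum over all $6$-sets. That sum vanishes, as we see by
exchanging $V_0$ and $V_2$. But $v/2\equiv6\pmod8$ gives
$\binom{v/2}5\equiv2\pmod4$, a contradiction.
\end{example}

\section{Orbit Absorbers}\label{sec:absorb}

An \emph{absorber} for a $t$-graph $F$ is a $t$-graph $A$ with no edge inside
$V(F)$ such that both $A$ and $A\cup F$ have decompositions. We use two known
theorems, neither of which involves a group.

\begin{theorem}[Glock, K\"uhn, Lo and Osthus \cite{GKLO}; see \cite{DKP}]\label{thm:gklo}
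Every divisible $t$-graph has an absorber.
\end{theorem}

\begin{theorem}[Delcourt and Postle \cite{DP22}; see \cite{DP24}]\label{thm:nibble}
For $r\ge2$ and $\sigma\in(0,1)$ there is $\tau\in(0,1)$ such that the following
holds for all large $D$. Let $Y$ and $Y'$ be disjoint sets. Let $\cH_1$ and
$\cH_2$ be $r$-uniform hypergraphs, possibly with repeated edges, on $Y$ and on
$Y\cup Y'$ respectively. Suppose that:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item all degrees in $\cH_1$ lie between $D-D^{1-\sigma}$ and $D$;
\item each edge of $\cH_2$ has exactly one vertex in $Y$;
\item the degrees in $\cH_2$ are at least $D^{1-\tau}$ on $Y$ and at most $D$ on $Y'$;
\item any two vertices lie in at most $D^{1-\sigma}$ edges of $\cH_1\cup\cH_2$.
\end{enumerate}
Then $\cH_1\cup\cH_2$ has a matching that covers $Y$.
\end{theorem}

We also use the bounded differences inequality and Chernoff's bound. The latter
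includes the following standard form. If $Y_1,Y_2,\ldots\in[0,c]$ are revealed
in turn and their conditional expectations always sum to at most $\mu$, then
\begin{equation}\label{eq:chernoff}
 \Pr\Bigl[\sum Y_i>2\mu\Bigr]\le e^{-\mu/(3c)}.
\end{equation}

The first two lemmas are localised forms of Theorems~\ref{thm:wilson}
and~\ref{thm:gklo}, proved by standard arguments.

\begin{lemma}\label{lem:cone}
Let $\bx$ be a divisible vector on the $t$-subsets of $S$, and let $Z$ be a set
of $k+t$ points outside $S$. Then $\bx$ is an integer combination of vectors
$\partial Q$, where $Q\subseteq S\cup Z$ and $Q\cap S$ lies in a $t$-set of the
support of $\bx$.
\end{lemma}

\begin{proof}
Consider the subsets $f$ of the $t$-sets in the support, in order of decreasing
size. We modify $\bx$ so that, after $f$ is treated, it vanishes on all $T$
with $T\cap S=f$. Let $|f|=j$. When we reach $f$, every $T\supseteq f$ in the
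current support has $T\cap S=f$. Hence the entries at the sets $f\cup Y$, with
$Y\subseteq Z$, form a vector on $Z$ that is divisible for the parameters
$(k-j,t-j)$. By Theorem~\ref{thm:wilson}, it is an integer combination of the
vectors of $(k-j)$-subsets $Y'$ of $Z$. Subtract the same combination of the
vectors $\partial(f\cup Y')$. This clears the entries with $T\cap S=f$, and it
otherwise changes only entries with $T\cap S\subsetneq f$. At the end the
vector is zero.
\end{proof}

An \emph{anti-edge} on a $t$-set $T$ is a $t$-graph $\partial B-T$, where $B$ is
a $k$-set that includes $T$. An edge-disjoint union of anti-edges on
$T_1,\dots,T_n$ is divisible whenever $T_1+\dots+T_n$ is divisible.

\begin{lemma}\label{lem:local}
Every divisible $t$-graph $F$ has an absorber each of whose edges meets $V(F)$
in a subset of an edge of $F$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cone},
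$F=\sum_{Q\in\cQ^+}\partial Q-\sum_{Q\in\cQ^-}\partial Q$ for two lists of
$k$-sets, each of which meets $V(F)$ in a subset of an edge of $F$. For each
$Q\in\cQ^+$ and each $t$-subset $T$ of $Q$, take an anti-edge on $T$ with its
own new points. Let $J$ be the union of these anti-edges. Then $J$ splits into
divisible pieces, one for each $Q\in\cQ^+$. Likewise $J\cup F$ splits into one
divisible piece for each $Q\in\cQ^-$ and one $k$-clique for each edge of $F$.

Add to $J$ an absorber for every piece of either kind, each with its own new
points, and call the result $A$. Absorbing the pieces of the first kind
decomposes $A$, and absorbing those of the second kind decomposes $A\cup F$.
Every edge of $A$ contains a new point and meets $V(F)$ within one of the sets
$Q$.
\end{proof}

We now fix the constants. Choose $s\ge(r+N+3)k$ so that every divisible
$t$-graph on at most $(r+N+3)k$ points has an absorber as in
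Lemma~\ref{lem:local}, with at most $s$ points in all. Let $\tau$ be given by
Theorem~\ref{thm:nibble} for $r$ and $\sigma=1/(4k)$. Put
\[
 \gamma=\tau/4,\qquad \rho=v^{-\gamma/s^t},\qquad \theta=\rho^{1/(2r)}.
\]
We take $\varepsilon$ small in terms of $k$ and $t$, and then $v$ large.
Implied constants depend only on $k$ and $t$. If $t=2$, we assume in this
section that $\iota(G)+1\le\varepsilon v$.

For $t=2$, call a pair $\{x,gx\}$ \emph{wild} if $g$ has more than
$\varepsilon v$ square roots in $G$. There are at most $1/\varepsilon$ such
elements $g$. They differ from the identity and form a set closed under
inversion and conjugation. For $t\ge3$, no pair is wild. A set is \emph{tame}
if it includes no wild pair.

A point $z\notin S$ \emph{extends $S$ in $H$} if it forms no wild pair with a
point of $S$ and, for every $(t-1)$-subset $f$ of $S$,
\[
 f\cup z\in H\qquad\text{and}\qquad
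 g(f\cup z)\not\subseteq S\cup z\quad\text{for all }g\ne1.
\]
In that case no edge $f\cup z$ shares its orbit with another $t$-subset of
$S\cup z$.

\begin{lemma}\label{lem:extend}
Let $H$ be $5\varepsilon$-dense and $|S|\le s$. If $S$ is tame, then all but
$O(\varepsilon v)$ points extend $S$ in $H$. If $S$ includes exactly one wild
pair and that pair is free, then all but $v/2+O(\varepsilon v)$ points do.
\end{lemma}

\begin{proof}
The conditions other than the last exclude $O(\varepsilon v)$ points. Suppose
that $g(f\cup z)\subseteq S\cup z$ with $g\ne1$. Then $gz\in S$. If $gx\in S$
for some $x\in f$, then $g$ is one of at most $s^2$ elements, and this accounts
for at most $s^3$ points $z$.

Otherwise $t=2$, $f=\{x\}$, $z=gx$ and $g^2x=y\in S$. The points $x$ and $y$
determine $g^2$, so they exclude at most $\varepsilon v$ points unless
$\{x,y\}$ is wild. If $\{x,hx\}$ is wild and free, then $h\ne h^{-1}$. These two
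elements have equally many square roots, so each has at most $v/2$. The two
orderings of the pair exclude the same points.
\end{proof}

The \emph{load} of a set $f$ in a list of sets is the number of pairs $(S,g)$
with $S$ in the list, $g\in G$ and $f\subseteq gS$. The list is
\emph{$\eta$-bounded} if every $(t-1)$-set has load at most $\eta v$. For a list
of free $t$-sets in distinct orbits, the load is the degree in the union of
those orbits. In an $\eta$-bounded list of $t$-sets, every $j$-set with
$0\le j<t$ has load at most $\eta v^{t-j}$. A single $t$-set contributes at most
$t$ to the load of a $(t-1)$-set, by semiregularity.

A \emph{task} is a pair $(F,A)$ of the following kind. First, $F$ is a nonempty
$t$-graph on $V$ with $V(F)$ tame. Second, $A$ is a $t$-graph on $V(F)\cup Z$,
where $Z$ is a set of new symbols and $|V(F)\cup Z|\le s$. Third, every edge of
$A$ meets $Z$, and meets $V(F)$ in a subset of an edge of $F$. To \emph{place}
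the task is to replace the symbols by distinct points outside $V(F)$.

\begin{lemma}\label{lem:place}
Let $H$ be $4\varepsilon$-dense, and let $(F_1,A_1),(F_2,A_2),\dots$ be tasks.
Suppose that the list of all edges of all the $F_i$ is $O(\theta)$-bounded.
Then the tasks can be placed, each on a tame set, so that the edges of all the
$A_i$ belong to $H$, lie in distinct orbits, and form an $O(\theta)$-bounded
list. We may also forbid, for the symbols of each task, a set of at most
$\varepsilon v$ points that depends on the earlier placements.
\end{lemma}

\begin{proof}
We place the tasks in order, and we stop if the load of some $(t-1)$-set in the
list of placed edges exceeds $2\mu$. The number $\mu=\Theta(\theta v)$ is
specified below. Until we stop, the unused orbits of $H$ form a
$5\varepsilon$-dense $t$-graph $H'$.

Call a map from the symbols of the next task to $V$ valid if each image, in
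turn, is not forbidden and extends in $H'$ the set formed by $V(F_i)$ and the
previous images. By Lemma~\ref{lem:extend}, at least half of all maps are
valid. Choose a valid map uniformly at random.

Fix a $(t-1)$-set $f$. Each task increases its load by $O(1)$. Let $e\in A_i$
and $g\in G$, and put $f'=f\cap g(e\cap V(F_i))$. Given the earlier placements,
the probability that $f\subseteq ge$ after this placement is at most
$2(t/v)^{t-1-|f'|}$. For a given $f'\subseteq f$, there are
$O(\theta v^{t-|f'|})$ such triples $(i,e,g)$, because $e\cap V(F_i)$ lies in
an edge of $F_i$. The conditional expectations of the increments therefore sum
to at most some $\mu=\Theta(\theta v)$. By \eqref{eq:chernoff} and a union
bound over $f$, with positive probability we never stop.
\end{proof}

For the rest of this section, $H$ is a $2\varepsilon$-dense $t$-graph with tame
edges.

\begin{lemma}\label{lem:reserve}
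There is a $G$-invariant $R\subseteq H$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item Every $(t-1)$-set lies in at most $2\rho v$ edges of $R$.
\item If $|S|\le s$, then some $z\notin S$ satisfies $f\cup z\in R$ for all
$(t-1)$-subsets $f$ of $S$.
\item If $|S|\le s$ and $S$ is tame, then at least $v^{1-\gamma}/4$ points
extend $S$ in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Include each orbit of $H$ independently with probability $\rho$. The degree in
(i) has mean at most $\rho v$. In (ii) and (iii), at least $v/2$ points have
the required property in $H$, and each keeps it in $R$ with probability at
least $\rho^{s^t}=v^{-\gamma}$. Each of these counts depends on $O(v)$ orbits,
and one orbit changes it by $O(1)$. So it differs from its mean by more than
$v^{2/3}$ with probability $\exp(-\Omega(v^{1/3}))$. Since $\gamma\le1/4$, a
union bound completes the proof.
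\end{proof}

We fix such an $R$ and call it the \emph{reserve}.

\begin{lemma}\label{lem:lattice}
The orbits in $R$ generate $\ZZ^X/\Lambda$. Every element of $\Lambda$ supported
on these orbits is an integer combination of vectors $[\partial B]$ with $B$ a
$k$-clique of $R$.
\end{lemma}

\begin{proof}
For each orbit outside $R$, choose a representative $T$. By
Lemma~\ref{lem:reserve}(ii), there is an anti-edge $\partial B_T-T$ in $R$.
Define an endomorphism $\psi$ of $\ZZ^X$ that fixes the orbits in $R$ and sends
each such $[T]$ to $[T-\partial B_T]$. Its image is supported on $R$, and it
induces the identity on $\ZZ^X/\Lambda$. This proves the first statement.

For the second, it suffices to express $\psi[\partial B]$ in the required form,
for every $k$-set $B$. For each $t$-subset $T$ of $B$ outside $R$, subtract
from $\partial B$ an image of the appropriate vector $\partial B_{T'}$, under
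an element that maps the representative $T'$ to $T$. We obtain a divisible
vector $\bx$ with $[\bx]=\psi[\partial B]$. It is supported on edges of $R$
inside a set $S$ of at most $(r+1)k$ points. By Lemma~\ref{lem:reserve}(ii),
there is a set $Z$ of $k+t$ further points such that every $t$-subset of
$S\cup Z$ that meets $Z$ is in $R$. The sets $Q$ given by Lemma~\ref{lem:cone}
are then cliques of $R$.
\end{proof}

The reserve has too many cliques for us to treat each of them separately. The
next lemma replaces them by a bounded list. The members of this list need not
be separated, and need not be cliques of $H$.

\begin{lemma}\label{lem:generate}
There is a $\theta$-bounded list $\cQ$ of tame $k$-sets such that, for every
$k$-clique $B$ of $R$, the vector $[\partial B]$ is congruent modulo $N$ to an
integer combination of the vectors $[\partial Q]$, $Q\in\cQ$.
\end{lemma}

\begin{proof}
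Identify $V$ with the group $\Gamma=G\times\ZZ_{v/m}$, so that $G$ acts by left
multiplication. Let $E\subseteq\Gamma$ consist of the identity and, if $t=2$,
the elements of $G$ with more than $\varepsilon v$ square roots in $G$. Thus
$|E|\le1+1/\varepsilon$. Call a tuple $a\in V^k$ \emph{proper} if
$a_i^{-1}a_j\notin E$ for all $i<j$. Equivalently, its entries are distinct and
form a tame set.

A \emph{face} is a map $I\to V$, where $I$ is a $t$-subset of $\{1,\dots,k\}$.
The faces of a tuple are its $r$ restrictions. The group $G$ has $v^k/m$ orbits
on tuples and $rv^t/m$ orbits on faces. Let $\bd(a)$ be the sum of the orbits
of the faces of $a$, with coefficients in $\ZZ/N\ZZ$. Put
\[
 \xi=\rho^{1/r}=\theta^2,\qquad q=\xi\rho^{-1}v^{t-k}\log v\le1.
\]
Choose three random sets, with all choices independent:
\begin{itemize}[nosep]
\item $\cK$ contains each orbit of faces with probability $\xi$;
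\item $\cS$ contains each orbit of tuples with probability $q$;
\item $\cP$ contains each triple $(i,j,u)$, with $1\le i<j\le k$ and
$u\in\Gamma$, with probability $1/2$.
\end{itemize}
Let $\cQ'$ be the set of orbits in $\cS$ that consist of proper tuples, each of
whose faces either has its orbit in $\cK$ or has an edge of $R$ as its image.
The set $\cP$ is used only in the analysis.

\smallskip\noindent\emph{Generation.}
Call a tuple $a$ \emph{allowed} if the orbits of its faces are in $\cK$ and
$(i,j,a_i^{-1}a_j)\in\cP$ for all $i<j$. This property depends only on the
orbit of $a$. Let $\cE_a$ be the event that $a$ is allowed and $\bd(a)$ is not
generated by the vectors $\bd(b)$ of the allowed tuples $b$ in the other orbits
of $\cS$. This event is independent of whether the orbit of $a$ is in $\cS$.

Suppose that $\cE_a$ holds for exactly $\ell$ orbits in $\cS$. Adding their
vectors one at a time gives a strictly increasing chain of subgroups of
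$(\ZZ/N\ZZ)^{\cK}$, so $\ell\le|\cK|\log_2N$. Now $\Gamma^k$ acts on tuples and
faces by right multiplication in each coordinate. It also acts on triples: the
element $(u_1,\dots,u_k)$ sends $(i,j,u)$ to $(i,j,u_i^{-1}uu_j)$. This action
commutes with $G$, preserves the distribution of $(\cK,\cS,\cP)$, and is
transitive on $V^k$. Hence $\Pr[\cE_a]$ is the same for every $a$. Taking
expectations gives
\[
 q\,\frac{v^k}{m}\Pr[\cE_a]\le\xi\,\frac{rv^t}{m}\log_2N,
 \qquad\text{so}\qquad \Pr[\cE_a]=O(\rho/\log v).
\]

Let $a$ be an ordering of a $k$-clique $B$ of $R$. Then $a$ is proper. Let
$\cD_a$ be the event that $a$ is allowed and $\cP$ contains no triple $(i,j,u)$
with $u\in E$. We have $\Pr[\cD_a]=\rho\,2^{-\binom k2(|E|+1)}$, and so
$\Pr[\cE_a\mid\cD_a]\le1/2$ for large $v$.

On $\cD_a$, all allowed tuples are proper. Moreover, the distribution of
$(\cK,\cS)$ given $\cD_a$ is obtained from the original distribution by adding
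the orbits of the faces of $a$ to $\cK$. The definition of $\cQ'$ already
admits these faces, since their images are edges of $R$. Consequently, in the
original distribution, $\bd(a)$ is generated by the vectors of $\cQ'$ with
probability at least $1/2$. List one underlying $k$-set for each orbit in
$\cQ'$. Replacing each face by its image, we see that this list generates
$[\partial B]$ modulo $N$ with probability at least $1/2$.

\smallskip\noindent\emph{Boundedness.}
Fix the entries of a tuple in $j$ positions, where $t-1\le j<k$, and fix one
more position. Count the entries in that position for which all
$\binom j{t-1}$ new faces have their orbits in $\cK$. The orbits involved are
all distinct, so this count is binomial with mean
$\xi^{\binom j{t-1}}v\ge\rho v$. With probability $1-\exp(-v^{\Omega(1)})$,
every such count is at most twice its mean.

Since $\sum_{j=t-1}^{k-1}\binom j{t-1}=r$, any $t-1$ prescribed entries then
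have $O(\rho v^{k-t+1})$ completions with all faces from $\cK$. By
Lemma~\ref{lem:reserve}(i), they also have $O(\rho v^{k-t+1})$ completions in
which some face has its image in $R$. Different completions lie in different
orbits. By Chernoff's bound, $O(q\rho v^{k-t+1})=O(\xi v\log v)$ of these
orbits are in $\cS$, again with probability $1-\exp(-v^{\Omega(1)})$. Our list
is therefore $O(\xi\log v)$-bounded with this probability.

\smallskip
Let $\cQ$ be the concatenation of $\lceil2k\log_2v\rceil$ independent lists.
Each of the at most $v^k$ cliques of $R$ fails to be generated with probability
at most $v^{-2k}$. Since $\xi\log^2v=o(\theta)$, the list $\cQ$ has both
required properties with positive probability.
\end{proof}

\begin{proposition}[Invariant absorbers]\label{prop:absorber}
There is a $G$-invariant $A\subseteq H\setminus R$, in which every $(t-1)$-set
has degree $O(\theta v)$, such that $A\cup L$ has a free $G$-invariant
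decomposition for every $G$-divisible $L\subseteq R$.
\end{proposition}

\begin{proof}
Take $\cQ$ from Lemma~\ref{lem:generate}, and fix a representative $T_O$ of
each $O\in X$. Give $O$ one \emph{slot} for each pair $(Q,T)$ with $Q\in\cQ$,
$T\subseteq Q$ and $T\in O$. Give it one spare slot if $O\subseteq R$. Order
the slots of $O$ linearly. Each slot will hold $N$ numbered anti-edges on
$T_O$. From them we form \emph{pieces} of two kinds.
\begin{enumerate}[label=(\alph*)]
\item For $Q\in\cQ$ and $1\le i<N$, take the $i$th anti-edge of every slot
$(Q,T)$, and move it by a fixed element of $G$ that maps $T_{[T]}$ to $T$. The
union of these $r$ anti-edges is the piece $F_{Q,i}$.
\item Any $N$ anti-edges that lie within at most $N$ consecutive slots of one
orbit form a piece.
\end{enumerate}
Each anti-edge takes part in $O(1)$ pieces.

The sets $T_O$, listed once per anti-edge, are tame and form an
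$O(\theta)$-bounded list. Use Lemma~\ref{lem:place} to place all the anti-edges
in $H\setminus R$. By forbidding $O(1/\varepsilon)$ points at each step, we
ensure that the point set of every piece is tame. The edges of the anti-edges
lie in distinct orbits, so each piece is an edge-disjoint union. It is
divisible, because $\partial Q$ and $NT_O$ are divisible.

The list of all edges of all pieces is $O(\theta)$-bounded. By
Lemmas~\ref{lem:local} and~\ref{lem:place}, we can place an absorber $A_F$ for
every piece $F$, using further distinct orbits of $H\setminus R$. Let $A$ be
the union of all the orbits used in the two rounds.

Let $L\subseteq R$ be $G$-divisible. By Lemmas~\ref{lem:lattice}
and~\ref{lem:generate}, there are integers $0\le c_Q<N$ with
\[
 \overline L+\sum_{Q\in\cQ}c_Q[\partial Q]\equiv0\pmod N.
\]
Select the pieces $F_{Q,i}$ with $i\le c_Q$. For each orbit $O\subseteq L$,
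join $T_O$ to one anti-edge of the spare slot, which gives a $k$-clique. By the
congruence, the number of unused anti-edges of each orbit is a multiple of $N$.
Every slot still holds at least one of them. List them in the order of their
slots, and cut the list into groups of $N$. Each group is a piece of kind (b),
and we select it.

Decompose $A_F\cup F$ for each selected piece $F$, and decompose $A_F$ for each
other piece. These blocks, together with the cliques on the sets $T_O$, use one
edge from each orbit of $A\cup L$. Their images form the required
decomposition.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\begin{restated}{Theorem}{thm:main}
For semiregular $G$ of large degree, an $\varepsilon$-dense $t$-graph has a free
$G$-invariant decomposition if and only if it is $G$-divisible.
\end{restated}

\begin{proof}
Necessity was shown in Section~\ref{sec:main}. Let $H$ be $\varepsilon$-dense
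and $G$-divisible. If $t=2$, then each point lies in $v-1-\iota(G)$ free pairs,
so $\iota(G)+1\le\varepsilon v$, as assumed in Section~\ref{sec:absorb}.

If wild pairs exist, then $m>\varepsilon v$, so $H$ has at most
$\varepsilon^{-2}$ orbits of wild edges. For each in turn, use
Lemma~\ref{lem:extend} to extend a representative to a separated $k$-clique of
the current graph. Take the images of this clique as blocks, and delete their
edges. Each deletion lowers the degrees by $O(1)$ and preserves
$G$-divisibility. We may therefore assume that $H$ is $2\varepsilon$-dense,
$G$-divisible, and has tame edges.

Take $R$ and $A$ from Lemma~\ref{lem:reserve} and
Proposition~\ref{prop:absorber}. Then $H^*=H\setminus(R\cup A)$ is
$3\varepsilon$-dense. Call a separated clique of $H^*$ \emph{clean}. For
$T\in H^*$, let $c_j(T)$ count the clean $j$-sets that include $T$.
Lemma~\ref{lem:extend} gives $c_j(T)=(1-O(\varepsilon))\binom{v-t}{j-t}$ for
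$j\in\{k,k+t\}$.

We first make the degrees nearly equal. Let $T\subseteq Z$ with $|T|=t$ and
$|Z|=k+t$. Apply Theorem~\ref{thm:wilson} to $NT$ on $Z$, and average over the
permutations of $Z$ that preserve $T$. This gives rationals $a_0,\dots,a_t$,
depending only on $k$ and $t$, with
$T=\sum_{B\subseteq Z}a_{|B\cap T|}\,\partial B$. Put $D_0=\binom{v-t}{k-t}$.
For a clean $k$-set $B$, define
\[
 \omega(B)=\frac12+\sum_{Z\supseteq B}\ \sum_{T\subseteq Z}
 \frac{D_0-c_k(T)}{2c_{k+t}(T)}\,a_{|B\cap T|},
\]
where $Z$ ranges over clean $(k+t)$-sets and $T$ over $t$-sets. The function
$\omega$ is $G$-invariant, and $\sum_B\omega(B)\,\partial B=\frac12D_0H^*$. The
double sum has $O(v^t)$ terms, each of size $O(\varepsilon v^{-t})$, so
$0\le\omega(B)\le1$.

Choose each orbit of clean $k$-sets independently, with probability $\omega$.
The separated $k$-sets through a given edge lie in distinct orbits. By
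Chernoff's bound, there is a choice in which each edge of $H^*$ lies in
$D_0/2\pm D_0^{2/3}$ chosen sets. Put $D=\lceil D_0/2+D_0^{2/3}\rceil$.

Let $Y$ and $Y'$ be the sets of orbits in $H^*$ and in $R$. Each orbit of
separated $k$-sets determines a set of $r$ orbits of $t$-sets. Let $\cH_1$ have
one such edge for each chosen orbit. Let $\cH_2$ have one for each orbit of
separated $k$-sets with one $t$-subset in $H^*$ and all others in $R$. The
degree of $[T]$ is the number of corresponding $k$-sets that include $T$.

Conditions (i) and (ii) of Theorem~\ref{thm:nibble} hold by construction. By
Lemma~\ref{lem:reserve}(iii), the degrees of $\cH_2$ on $Y$ are
$\Omega(v^{(1-\gamma)(k-t)})$, which exceeds $D^{1-\tau}$. A $k$-set counted in
the degree of a vertex of $Y'$ includes a second edge of $R$. So these degrees
are $O(\rho v^{k-t})$, which is less than $D$. Finally, a $(t-1)$-set lies in at
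most $t$ members of any orbit. Hence $O(v^{k-t-1})$ of the $k$-sets through $T$
include a member of a given other orbit, and (iv) holds.

The resulting matching is a free $G$-invariant packing that covers $H^*$ and
part of $R$. Let $L$ be the rest of $R$. Taking the empty graph in
Proposition~\ref{prop:absorber} shows that $A$ is $G$-divisible. So are $H$ and
the covered part, and hence so is $L$. Proposition~\ref{prop:absorber} now
decomposes $A\cup L$.
\end{proof}

\begin{restated}{Theorem}{thm:steiner}
For large $v$, a free $G$-invariant $S(t,k,v)$ exists if and only if the
complete $t$-graph has free edges and is $G$-divisible. Condition
\eqref{eq:count} is necessary. It is sufficient if no prime $p\le t-2$ divides
both $k$ and $m$, and in particular if $t\le4$.
\end{restated}

\begin{proof}
The stabiliser of a $t$-set fixes the block through it. So all $t$-sets are
free if a free system exists, and the first statement follows from
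Theorem~\ref{thm:main}. Let $p^a$ divide $\gcd(m,j)$. A subgroup of order $p^a$
preserves some $j$-set and acts freely on the $\lambda_j$ blocks through it.
This proves that \eqref{eq:count} is necessary.

Now assume \eqref{eq:count}. The case $j=t$ gives $\gcd(m,t)=1$, so all
$t$-sets are free. It also shows that the condition on primes holds when
$t\le4$. Let $K$ be the complete $t$-graph. For each prime $p$, we find a
vector $\by$ over the local ring $\ZZ_{(p)}$ that is divisible over this ring
and satisfies $\sum_{g\in G}g\by=K$. Then $[\by]=\overline K$, so the order of
$\overline K$ in $\ZZ^X/\Lambda$ is prime to $p$. Since this holds for all $p$,
the graph $K$ is $G$-divisible.

If $p\nmid m$, take $\by=K/m$. From now on let $p\mid m$, so that $p\mid v$ and
$p\nmid t$.

Suppose that $p\nmid k$ or $p>t$. Let $W$ contain one point from each orbit,
and put $\by(T)=|T\cap W|/t$. Then $\sum_gg\by=K$. If $|f|=j<t$ and
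$|f\cap W|=i$, then
\[
 \frac{t\deg_\by(f)}{n_j}=i\lambda_j+\Bigl(\frac vm-i\Bigr)(t-j)\frac{\lambda_j}{v-j},
 \qquad\text{where}\quad\frac{\lambda_j}{v-j}=\frac{\lambda_{j+1}}{k-j}.
\]
For $j=0$, this is the integer $t\lambda_0/m$. If $p\nmid j$, then
$p\nmid v-j$. If $p\mid j$ and $j>0$, then $p<t$, so $p\nmid k-j$. Thus the
expression lies in $\ZZ_{(p)}$ in every case.

The remaining case is $p\mid k$ and $t=p+1$. Here $p$ divides
$\lambda_p=(v-p)/(k-p)$, so $p^2\mid v-p$ and $p^2\nmid m$. Let
$U=\langle g\rangle$ be a subgroup of order $p$. Its index is prime to $p$, so
it suffices to find $\by$ for $U$. The ratios $\lambda_j/\lambda_{j+1}$ are
units for $0<j<p$. Together with \eqref{eq:count}, this gives $p\mid\lambda_j$
for all $j\le p$. It is therefore enough that every $p$-set has degree
$\mu=(v-p)/p$ in $\by$, for then $\deg_\by(f)=n_j\lambda_j/p$ when $|f|=j\le p$.

Let $\sh$ send a $t$-set to the sum of its $p$-subsets, and let $K'$ be the
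complete $p$-graph. Let $\by_0$ consist of one $t$-set from each $U$-orbit, and
put $\be=\sh(\by_0)-\mu K'$. Then $\sum_{u\in U}u\be=0$. Considering one orbit
at a time, we find an integer vector $\bw$ with $\be=g\bw-\bw$.

All point degrees of $\be$ are multiples of $p$, since $p\mid\mu$. So the point
degrees of $\bw$ are constant modulo $p$ on each $U$-orbit of points. These
orbits are $p$-sets fixed by $g$. Subtracting multiples of them from $\bw$, we
may assume that all its point degrees are multiples of $p$. For the parameters
$(p+1,p)$, the moduli in Theorem~\ref{thm:wilson} are $p+1-j$, and only $j=1$
gives a multiple of $p$. Hence $\bw=\sh(\bw')$ for some $\bw'$ over
$\ZZ_{(p)}$. The vector $\by=\by_0-g\bw'+\bw'$ satisfies $\sum_uu\by=K$ and
$\sh(\by)=\mu K'$.
\end{proof}

\begin{restated}{Theorem}{thm:packing}
Let $G$ be semiregular of large degree, with $\iota(G)\le\varepsilon_0v$ if
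$t=2$. Then some free $G$-invariant packing covers all but
$O((v+m\,d(G))v^{t-2})$ of the free $t$-sets.
\end{restated}

\begin{proof}
We first bound the number of generators of $\ZZ^X/\Lambda$. Fix a point $x$.
Join it to one point of every other orbit, and to $gx$ for each of $d(G)$
generators $g$. The images of these edges form a connected graph on $V$ with at
most $v/m+d(G)$ orbits of edges. In a connected graph, any $t$-set can be turned
into any other by repeatedly moving one point along an edge to a vacant point.
Hence $\ZZ^X$ is generated by one orbit together with the differences
$\Delta_f=[f\cup z]-[f\cup z']$. Here $\{z,z'\}$ is one of the chosen edges, and
$f$ is a $(t-1)$-set that avoids it.

For each chosen edge, fix a $(k-t)$-set $Z$ that avoids it. If
$f\cap Z=\emptyset$, then
\[
 \sum_{f'\subseteq f\cup Z,\ |f'|=t-1}\Delta_{f'}
 =[\partial(f\cup Z\cup z)]-[\partial(f\cup Z\cup z')]\in\Lambda.
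\]
Modulo $\Lambda$, we therefore need only the sets $f$ that meet $Z$. The
quotient has exponent dividing $N$, so its order is at most $2^\ell$ for some
$\ell=O((v/m+d(G))v^{t-2})$.

Put $\varepsilon_0=\varepsilon/2$, and let $H$ consist of all free $t$-sets. For
$t\ge3$, the first paragraph of the proof of Lemma~\ref{lem:extend} shows that
a $(t-1)$-set lies in $O(1)$ sets that are not free. For $t=2$, the
corresponding number is $\iota(G)$. So $H$ is $(2\varepsilon/3)$-dense. Choose a
reserve $R$ among its tame edges. By Lemma~\ref{lem:lattice}, the orbits in $R$
generate $\ZZ^X/\Lambda$, and a minimal generating subset of them has at most
$\ell$ members. Thus
\[
 \overline H+\sum_Tc_T[T]\in\Lambda,\qquad 0\le c_T<N,
\]
where $T$ ranges over at most $\ell$ edges of $R$ in distinct orbits.

By Lemma~\ref{lem:place}, we can place $c_T$ anti-edges on each $T$, inside
$H$. Let $L$ be the union of the orbits used. Then
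$\overline L\equiv-\sum c_T[T]\equiv\overline H$ modulo $\Lambda$, and
$|L|=O(m\ell)$. The graph $H\setminus L$ is $\varepsilon$-dense and
$G$-divisible, and Theorem~\ref{thm:main} decomposes it.
\end{proof}

\begin{restated}{Theorem}{thm:general}
Every permutation group $G$ of large degree satisfies
$P_G(v,k,t)\ge(1-\zeta-c\,\alpha_{k,t}(G))\binom vt/\binom kt$, where
$c=c(k,t,\zeta)$.
\end{restated}

\begin{proof}
We use \cite[Proposition~11]{Chee}, which gives $\delta=\delta(k,t,\zeta)>0$
with the following property. Let $\cF$ be a $G$-invariant family of separated
$k$-sets, with each $t$-set in at most $D$ members. Suppose that, for $t$-sets
$T$ and $S$ in distinct orbits, at most $\delta D$ members include $T$ and an
image of $S$. Then $P_G(v,k,t)\ge|\cF|/((1+\zeta/2)D)$.

Put $\alpha=\alpha_{k,t}(G)$, $D=\binom{v-t}{k-t}$ and $\eta=\delta/(2r)$. For a
$(t-1)$-set $f$ and an orbit $O$, let $\mu(f,O)$ be the proportion of points
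$z\notin f$ with $f\cup z\in O$. Choose $f$ uniformly, and then choose
$z,z'\notin f$ uniformly and independently. If $z\ne z'$ and
$[f\cup z]=[f\cup z']$, then no $k$-set through $f\cup\{z,z'\}$ is separated.
Hence
\[
 \EE\,\mu(f,[f\cup z])=\Pr\bigl[[f\cup z]=[f\cup z']\bigr]\le\alpha+2/v.
\]
Call a $t$-set $T$ \emph{heavy} if $\mu(f,[T])>\eta$ for some $(t-1)$-subset $f$
of $T$. This property is $G$-invariant. By Markov's inequality, the proportion
of heavy $t$-sets is at most $t(\alpha+2/v)/\eta$.

Let $\cF$ consist of the separated $k$-sets with no heavy $t$-subset. Then
\[
 |\cF|\ge\bigl(1-\alpha-rt(\alpha+2/v)/\eta\bigr)\binom vk.
\]
If $S$ is heavy, no member of $\cF$ includes an image of $S$. Otherwise every
$(t-1)$-set lies in at most $\eta v$ images of $S$. Complete $T$ to a $k$-set by
adding random points. Each of the other $t$-subsets contains a random point, and
by exposing that point last we see that it is an image of $S$ with probability
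at most $2\eta$. So at most $2r\eta D=\delta D$ members include $T$ and an image
of $S$. The theorem follows with $c=1+rt/\eta$.
\end{proof}

\section{Applications}\label{sec:applications}

Table~\ref{tab:summary} compares the results of this section with earlier work.
Block sizes and correlations are fixed, and $v$ is large.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{4.3cm}>{\raggedright\arraybackslash}p{5.9cm}>{\raggedright\arraybackslash}p{4.3cm}@{}}
\toprule
Object & Earlier work & This paper\\
\midrule
$(v,w,1)$ OOCs & exact size for $w\le4$ \cite{BW,CSW,ZCF} and for special $v$ & exact size for all $w$\\\addlinespace
$(v,w,\lambda)$ OOCs & relative error $o(1)$ in \eqref{eq:johnson} \cite{Chee} & relative error $O(1/v)$\\\addlinespace
Cyclic $S(2,k,v)$ & $k\le4$ \cite{Peltesohn,ZFW}; special $v$, such as primes \cite{Wilson72} & all $k$, all admissible $v$\\\addlinespace
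Cyclic $S(3,4,v)$ & special $v$; see \cite{LiuFeng} & all admissible $v$\\
\bottomrule
\end{tabular}
\caption{Consequences of the main theorems for large $v$.}\label{tab:summary}
\end{table}

We test $G$-divisibility by duality. By Theorem~\ref{thm:wilson}, the
homomorphisms to $\QQ/\ZZ$ that vanish on all vectors $\partial B$ are those of
the form
\begin{equation}\label{eq:dual}
 \chi(T)=\sum_{f\subsetneq T}h(f),\qquad\text{with }n_{|f|}h(f)=0\text{ for all }f.
\end{equation}
A $t$-graph $H$ is $G$-divisible if and only if $\chi(\overline H)=0$ for every
$G$-invariant $\chi$ of this form. Note that $h$ itself need not be invariant.

\begin{lemma}\label{lem:cayley}
Let $t=2$, and let $G$ act on itself by left multiplication. Let $D\subseteq G$
satisfy $D\cap D^{-1}=\emptyset$. The graph with edges $\{x,xd\}$, for $x\in G$
and $d\in D$, is $G$-divisible if and only if $\binom k2$ divides $|D|$ and,
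when $k$ is odd, $|D\setminus U|$ is even for every subgroup $U$ of index two.
\end{lemma}

\begin{proof}
In \eqref{eq:dual} we have $\chi(\{x,y\})=c+h(x)+h(y)$, with $rc=0$ and
$(k-1)h=0$. Invariance means that $h(gx)-h(x)=-(h(gy)-h(y))$ for all $x\ne y$.
So this difference is a constant $\eta(g)$ with $2\eta(g)=0$. The map $\eta$ is
a homomorphism, and it vanishes if $k$ is even. Therefore
$\chi(\{x,xd\})=c'+\eta(d)$, where $c'=c+2h(1)$ and $rc'=0$. Conversely, all
such $c'$ and $\eta$ give an invariant $\chi$.
\end{proof}

\subsection{Optical Orthogonal Codes}

\begin{corollary}\label{cor:ooc1}
Let $w\ge3$. For all large $v$,
\[
 \Phi(v,w,1)=\left\lfloor\frac{v-1}{w(w-1)}\right\rfloor,
\]
unless $w$ is odd, $v\equiv2\pmod{w(w-1)}$ and $v\equiv4,6\pmod8$. In that case
$\Phi(v,w,1)$ is smaller by exactly one.
\end{corollary}

\begin{proof}
Let $k=w$ and $D_0=\{1,\dots,\lfloor(v-1)/2\rfloor\}$. Up to sign, the
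differences of a code of size $M$ form a set $D\subseteq D_0$ of size $Mr$ that
satisfies Lemma~\ref{lem:cayley}. Conversely, by Theorem~\ref{thm:main}, every
such $D$ that omits at most $r$ elements of $D_0$ comes from a code. The parity
condition arises only when $w$ is odd and $v$ is even, and it can be met
whenever at least one element is omitted. Thus $M=\lfloor|D_0|/r\rfloor$ is
attained unless $r$ divides $|D_0|=v/2-1$ and the number $\lfloor v/4\rfloor$ of
odd elements of $D_0$ is odd. In that case we omit $r$ elements.
\end{proof}

For $w=3$, the exceptions are the known classes $v\equiv14,20\pmod{24}$.

\begin{corollary}\label{cor:ooc}
Let $\lambda\ge1$ and $w\ge\lambda+2$. The two sides of \eqref{eq:johnson}
differ by $O(v^{\lambda-1})$. Suppose that $v$ is large, and that either
$\lambda\le3$ or no prime less than $\lambda$ divides both $v$ and $w$. Then
equality holds in \eqref{eq:johnson} if and only if
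\[
 \gcd(v,j)\binom{w-j}{\lambda+1-j}\ \text{ divides }\ \binom{v-j}{\lambda+1-j},
 \qquad 0\le j\le\lambda+1.
\]
\end{corollary}

\begin{proof}
We have $\Phi(v,w,\lambda)=P_G(v,w,\lambda+1)/v$ with $G=\ZZ_v$, and
$\nu_t(G)\le v^{t-1}$ by \cite[Lemma~1]{Chee}. Apply Theorems~\ref{thm:packing}
and~\ref{thm:steiner}.
\end{proof}

The sizes of multidimensional OOCs, signature pattern codes and free
quasi-cyclic constant-weight codes are expressed through $P_G(v,k,t)$ in
\cite[Section~5]{Chee}. The groups involved have at most two generators and at
most three involutions. Theorem~\ref{thm:packing} therefore lowers the relative
error for each of these families from $o(1)$ to $O(1/v)$.

\subsection{Difference Families and Cyclic Steiner Systems}

A \emph{$(G,k,1)$ difference family} is a set of orbit representatives of a
free $S(2,k,|G|)$ on $G$, where $G$ acts on itself by left multiplication.

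\begin{corollary}\label{cor:df}
Let $k\ge3$, and let $v$ be large. A group $G$ of order $v$ has a $(G,k,1)$
difference family if and only if $v\equiv1\pmod{k(k-1)}$. A cyclic $S(2,k,v)$
exists if and only if $v\equiv1$ or $k\pmod{k(k-1)}$.
\end{corollary}

\begin{proof}
The first statement is Theorem~\ref{thm:steiner} with $t=2$ and $m=v$. For the
second, suppose that a block satisfies $B+u=B$ with $u\ne0$. For $x,y\in B$,
the blocks $B$ and $B+y-x$ share $\{y,y+u\}$, so they coincide. Hence $B$ is a
coset of the subgroup of order $k$, and counting differences gives necessity.

If $v\equiv k\pmod{k(k-1)}$, take the cosets of this subgroup as blocks. They
cover every pair that is not free, and they leave $(v-k)/2$ orbits of pairs.
If $k$ is odd, then so is $v$. Lemma~\ref{lem:cayley} and
Theorem~\ref{thm:main} complete the system.
\end{proof}

\begin{corollary}\label{cor:sqs}
For large $v$, a cyclic $S(3,4,v)$ exists if and only if $v\equiv2,4\pmod6$,
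and a free cyclic $S(3,4,v)$ exists if and only if $v\equiv2,10\pmod{24}$.
\end{corollary}

\begin{proof}
The second statement is Theorem~\ref{thm:steiner}. The congruence in the first
is the usual necessary condition, so assume that it holds. All triples are then
free. They form $(v-1)(v-2)/6$ orbits, and this number is odd exactly when
$4\mid v$.

If $4\mid v$, take the translates of $\{0,v/4,v/2,3v/4\}$ as blocks. They cover
one orbit of triples. If the number of remaining orbits is not a multiple of
four, take also the translates of $\{0,1,v/2,v/2+1\}$, which cover two more
orbits. Let $H$ consist of the uncovered triples. It is divisible, its number
of orbits is a multiple of four, and the degree of $\{0,v/2\}$ in $H$ is a
multiple of four. By Theorem~\ref{thm:main}, it suffices to show that $H$ is
$G$-divisible.

Let $\chi$ be invariant and as in \eqref{eq:dual}. Its $3$-primary part $\chi'$
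satisfies $v\chi'(\overline H)=\chi'(H)=0$, and so $\chi'(\overline H)=0$. Its
$2$-primary part is $c+h(x,y)+h(x,z)+h(y,z)$, with $4c=0$ and $2h=0$.

We may take $h$ to be invariant, by the following argument from the theory of
two-graphs (compare \cite{MS}). The function $h(x+1,y+1)-h(x,y)$ sums to zero
on every triangle, so it equals $u(x)+u(y)$ for some $u$ with $2u=0$. Summing
over the pairs $(i,i+v/2)$ with $0\le i<v/2$ gives $\sum_xu(x)=0$. Thus
$u(x)=u'(x+1)-u'(x)$ for some $u'$ with $2u'=0$. Adding $u'(x)+u'(y)$ to
$h(x,y)$ makes $h$ invariant and leaves $\chi$ unchanged.

Let $G_f$ be the stabiliser of a pair $f$. Summing over the orbits of pairs, we
get
\[
 \chi(\overline H)=\frac{|H|}{v}\,c+\sum_{[f]}\frac{\deg_H(f)}{|G_f|}\,h(f).
\]
The first coefficient is a multiple of four and all the others are even, so
$\chi(\overline H)=0$.
\end{proof}

\section{Concluding Remarks}

Theorem~\ref{thm:main} reduces the existence of large free Steiner systems, for
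every semiregular group, to linear algebra over the integers. We have not
evaluated this criterion in closed form when a prime $p\le t-2$ divides both
$k$ and $|G|$. Example~\ref{ex:five} shows that further congruences appear
there. Systems with short block orbits can be constructed by choosing those
orbits first, as in Corollaries~\ref{cor:df} and~\ref{cor:sqs}, but we have no
classification of them for general $t$ and $k$.

For $\lambda\ge2$, Corollary~\ref{cor:ooc} gives the exact value of
$\Phi(v,w,\lambda)$ only when equality holds in \eqref{eq:johnson}. We also do
not know whether the term $m\,d(G)$ in Theorem~\ref{thm:packing} can be
omitted. Finally, we have not estimated $v_0$, and the proofs give no
information about small orders.

\end{document}
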